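# Deterministic counting of edge colorings when $q\ge\Delta+O(\Delta^{3/4})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of proper $q$-edge colorings of a simple graph with maximum degree $\Delta$.

We give a fully polynomial-time approximation scheme (**FPTAS**) for every fixed $\Delta$ and every $q\ge\Delta+C\Delta^{3/4}$, where $C$ is an absolute constant. This improves the condition $q\ge3\Delta$ of Chen, Wang, Zhang and Zhang (2025) to an asymptotically optimal one.

The algorithm rests on a zero-free disc for a polynomial that interpolates between the Bethe approximation and the true count. We establish the disc by a maximum principle. As a further consequence, the expected number of colors available to an uncolored edge is determined locally, even where weak spatial mixing fails.

## 1 Introduction

By Vizing's theorem [Viz64], a simple graph with maximum degree $\Delta$ has a proper edge coloring with $\Delta+1$ colors. Approximate counting on general graphs has needed many more. Glauber dynamics was shown to mix rapidly for $q>(2+o(1))\Delta$ in [WZZ24], building on [ALOG21], and for $q\ge2\Delta+O(1)$ by Haqi [Haq26]. Mizgerd's recent theorem on vertex colorings [Miz26], applied to line graphs, gives $q\ge2\Delta$. These results yield randomized counting algorithms. The question of going below $2\Delta$ is discussed in [DKLP25].

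The work closest to ours is that of Chen, Wang, Zhang and Zhang [CWZZ25]. They proved coupling independence for $q\ge3\Delta$ and deduced an **FPTAS** using [CFGZZ24]. Shao and Shi [SS26] later derived zero-free regions from coupling independence. It is also shown in [CWZZ25] that weak spatial mixing fails on trees when $q\le2\Delta-2$. Below $2\Delta$, one therefore cannot rely on decay of correlation under arbitrary pinnings. We show that deterministic counting remains possible almost down to $\Delta$.

**Theorem 1 (Informal).** *There is an absolute constant $C$ such that, for every fixed $\Delta$ and every $q\ge\Delta+C\Delta^{3/4}$, there is an **FPTAS** for the number of proper $q$-edge colorings of simple graphs with maximum degree $\Delta$.*

No girth assumption is made. The leading term $\Delta$ is optimal, since for $q=\Delta\ge3$ it is NP-hard to decide whether the count is positive [Hol81, LG83]. The exponent in our running time is $O(\Delta^{1/4}\log\Delta)$, and $O(\log\Delta)$ when $q\ge(1+\Omega(1))\Delta$. The exponent in [CWZZ25] is $\Delta^{O(\Delta\log\Delta)}$.

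We do not reach the natural endpoint $q\ge\Delta+1$. Unlike the result of [CWZZ25], our theorem does not cover color lists. Since $C$ is not optimized, it improves on $3\Delta$ only for large $\Delta$.

We use Barvinok's interpolation method [Bar16] in the form of Patel and Regts [PR17]. It was applied in [Reg18] to edge-coloring models whose vertex constraints are nearly constant. Here it is applied to the generating polynomial $P_G(z)$ of the loop series of Chertkov and Chernyak [CC06]. This polynomial keeps the vertex constraints exact and relaxes the requirement that the two ends of an edge agree.

**Theorem 2 (Informal).** *Under the same condition, $P_G$ has no zeros in a disc about the origin whose radius exceeds $1$ and depends only on $q$ and $\Delta$.*

**Theorem 3 (Informal).** *Under the same condition, the expected number of colors available to an edge $e$ in a uniform coloring of $G-e$ is determined by the radius-$r$ neighborhood of $e$, up to an error exponentially small in $r$.*

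### 1.1 Technical contribution

**A maximum principle.** We attach a variable to each vertex–color pair and let edges act as differential operators, in the spirit of Gurvits's work on permanents [Gur08]. We divide the resulting polynomial by an explicit barrier and maximize the modulus over all complex points and over a family of modified instances. Every maximizer turns out to be a prescribed base point, so the polynomial cannot vanish there.

**Marked edges.** At a maximizer, the barrier bounds all nearby values. Cauchy's estimate then substitutes for concentration of measure, which is unavailable for complex weights. This handles linear statistics. To handle the quadratic statistic attached to an edge, we allow instances in which some edge operators are recentered. Few such edges can meet at a vertex, because one vertex cannot be strongly correlated with many different neighbors. This is analogous to monogamy of entanglement [BH13].

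**From approximate to exact.** A recursion of Heilmann–Lieb type [HL72] shows that a maximizer approximately solves the mean-field equations. The barrier contains a small $\ell_1$ term, which creates a corner at the base point. The errors are too small to move the maximizer off this corner, so they do not accumulate with the size of the graph.

### 1.2 Organization of the paper

Section 2 introduces the polynomials. Section 3 derives the **FPTAS** and Theorem 3 from zero-freeness. Section 4 sets up the maximum principle, Section 5 derives the mean-field equations, and Section 6 completes the proof of zero-freeness.

## 2 Preliminaries

Let $G=(V,E)$ be a simple graph with $n$ edges and maximum degree $\Delta$. We identify $H\subseteq E$ with the graph $(V,H)$. We write $H(v)$ for its edges at $v$, $d_H(v)=|H(v)|$, and $Z(H)$ for its number of proper $q$-edge colorings. The falling factorial is $q^{\underline d}$.

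A *site* is an element $i=(v,c)$ of $I=V\times[q]$. A vector $y\in\mathbb C^I$ has blocks $y_v\in\mathbb C^q$. Products and quotients of vectors are entrywise. We write $y^\top$ for the transpose and $y^*$ for the conjugate transpose. Matrix norms are induced norms. For $y\in\mathbb C^q$, let $m(y)$ be the mean of its entries, $\Pi y=m(y)\mathbf 1$, and $\Pi^\perp=\mathrm{Id}-\Pi$.

We work with a parameter $\varepsilon$ satisfying
$$0<\varepsilon\le\tfrac1{10},\qquad \Delta\le(1-5\varepsilon)q,\qquad \alpha:=\frac1{\varepsilon q^{1/4}}\le\alpha_0, \tag{1}$$
where $\alpha_0$ is a small absolute constant. We set
$$g=q^{-1/2},\qquad p=q^{-1/16},\qquad \kappa=\lceil\sqrt q\,\rceil,\qquad\lambda=1+3\varepsilon .$$
Thus $q$ is large, $1/\varepsilon\le q^{1/4}$, $g=\alpha^2\varepsilon^2$ and $1/(\varepsilon q)=\alpha^4\varepsilon^3$. The constants in $O(\cdot)$ and $\lesssim$ are absolute, and $\alpha_0$ is chosen after all of them.

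### 2.1 The loop polynomial

Choose independent uniform injections $\sigma_v:E(v)\to[q]$. For $H\subseteq E$, define
$$P_H(z)=\mathbb E\prod_{e=uv\in H}\bigl(1-z+zq\,\mathbb 1[\sigma_u(e)=\sigma_v(e)]\bigr).$$
A restriction of a uniform injection is uniform, so $P_H$ depends only on the graph $H$. It is multiplicative over connected components, $P_H(0)=1$, and
$$Z(H)=P_H(1)\,q^{-|H|}\prod_v q^{\underline{d_H(v)}}. \tag{2}$$

### 2.2 Weighted edge operators

Let $|z|\le1+\varepsilon$ and $\rho\in[0,1]^{E\times[q]}$. For $e=uv$ and $\xi\in\mathbb C^I$, define
$$R_e=\Pi^\perp\operatorname{diag}(\rho_e)\Pi^\perp,\qquad K_e=\Pi+zR_e,\qquad B_e=\Pi+R_e,\qquad L_e(\xi)=\tfrac1q\,\xi_u^\top K_e\xi_v .$$
These matrices are symmetric, with diagonal entries $O(1)$ and off-diagonal entries $O(1/q)$. Also $0\preceq R_e\preceq B_e\preceq\mathrm{Id}$ and $\|K_e\|_2\le1+\varepsilon$.

With $\partial=(\partial/\partial t_i)_{i\in I}$, define a multi-affine polynomial and its *base point* by
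$$F_{H,\rho}(t)=\prod_{e\in H}L_e(\partial)\prod_{i\in I}t_i,\qquad t^H_{v,c}=1-\frac{d_H(v)}q .$$
When $\rho\equiv1$, the coefficient of $\xi_{u,c}\xi_{v,c'}$ in $L_e$ is $q^{-2}(1-z+zq\mathbb 1[c=c'])$. No variable can be differentiated twice, so
$$F_{H,\mathbf 1}(t^H)=P_H(z)\prod_v\nu(d_H(v)),\qquad \nu(d)=q^{\underline d}\,q^{-d}(1-d/q)^{q-d}. \tag{3}$$
At $z=0$, the polynomial $F_{H,\rho}$ does not depend on $\rho$.

Given $(H,\rho)$, let $B$ be block diagonal with blocks $\frac1q\sum_{e\in H(v)}B_e$. Define
$$M=(1-\varepsilon)\mathrm{Id}-\lambda B,\qquad (Ay)_v=\frac1q\sum_{e=uv\in H(v)}\bigl(zR_ey_u-\Pi y_v\bigr).$$

**Lemma 4.** *The matrix $M$ is real symmetric and $\varepsilon\,\mathrm{Id}\preceq M\preceq\mathrm{Id}$. Moreover, $\|M^{-1}\|_1=\|M^{-1}\|_\infty\le3/\varepsilon$ and $\|(\mathrm{Id}+A)^{-1}\|_\infty\le1/\varepsilon$.*

*Proof.* The first claim follows from $1-\varepsilon-\lambda(1-5\varepsilon)\ge\varepsilon$.

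For $y\in\mathbb C^q$, let $[y]$ be the radius of the smallest disc containing its entries. This is a seminorm, and $\|y\|_\infty\le|m(y)|+2[y]$. A disc containing the entries of $\Pi^\perp y$ contains their mean $0$. It therefore still contains them after each is multiplied by a number in $[0,1]$. Hence $[R_ey]\le[y]$. Also $m(R_ey)=0$ and $[\Pi y]=0$.

For $y\in\mathbb C^I$, it follows that $[(My)_v]\ge\varepsilon[y_v]$ and $|m((My)_v)|\ge\varepsilon|m(y_v)|$. This gives the bound on $M^{-1}$.

If $f=(\mathrm{Id}+A)y$, then $|m(f_v)|\ge5\varepsilon|m(y_v)|$ for every $v$. At a vertex maximizing $[y_v]$, we have $[f_v]\ge(1-(1+\varepsilon)(1-5\varepsilon))[y_v]\ge4\varepsilon[y_v]$. Thus $\|y\|_\infty\le\|f\|_\infty/\varepsilon$. ∎

## 3 FPTAS for counting edge colorings when $q\ge\Delta+C\Delta^{3/4}$

The formal version of Theorem 1 is as follows.

**Theorem 5.** *There are an absolute constant $C$ and a deterministic algorithm with the following property. Given a simple graph $G$ with $n$ edges and maximum degree $\Delta\ge2$, an integer $q\ge\Delta+C\Delta^{3/4}$ and $0<\delta<1$, it outputs $\hat Z$ with $(1-\delta)Z(G)\le\hat Z\le(1+\delta)Z(G)$ in time*
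$$(n/\delta)^{O\left(\frac q{q-\Delta}\log\Delta\right)}(\log q)^{O(1)}.$$

The main ingredient is the formal version of Theorem 2, which we prove in Sections 4–6.

**Theorem 6.** *Assume (1). For all $|z|\le1+\varepsilon$ and $H\subseteq E$, we have $P_H(z)\ne0$. Moreover, $P_{H-e}(z)/P_H(z)=1+O(q^{-1/2})$ for every $e\in H$.*

*Proof of Theorem 5.* Take $\varepsilon=\min\{\frac1{10},\frac{q-\Delta}{5q}\}$. If $q\ge2\Delta$, then $\alpha\le10C^{-1/4}$, and otherwise $\alpha\le10/C$. So (1) holds for large $C$.

Write $\log P_G(z)=\sum_{j\ge1}a_jz^j$. The polynomial $P_G$ has at most $n$ roots, all of modulus greater than $1+\varepsilon$. Hence $|a_j|\le n(1+\varepsilon)^{-j}$. Since $1/\varepsilon=O(n)$, the first $k=O(\varepsilon^{-1}\log(n/\delta))$ coefficients determine $\log P_G(1)$ to within $\delta/4$. By (2), it suffices to compute them.

Define the formal power series
$$\phi_H=\sum_{H'\subseteq H}(-1)^{|H\setminus H'|}\log P_{H'},\qquad\text{so that}\qquad\log P_G=\sum_{H\subseteq E}\phi_H .$$
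If each edge is given its own variable $z_e$, then $\phi_H$ collects the monomials of $\log P_G$ whose set of variables is exactly $H$. Thus $z^{|H|}$ divides $\phi_H$. By multiplicativity, $\phi_H=0$ unless the edge set $H$ is connected. Only connected sets of at most $k$ edges therefore matter.

Each such set is the edge set of a walk of length at most $2k$, so they can be listed in time $n^{O(1)}\Delta^{O(k)}$. For each of them,
$$P_H(z)=\sum_{H'\subseteq H}z^{|H'|}(1-z)^{|H\setminus H'|}P_{H'}(1).$$
The value $P_{H'}(1)$ is given by (2) and $Z(H')=\sum_j s_j\,q^{\underline j}$, where $s_j$ counts the partitions of $H'$ into $j$ nonempty matchings. Dynamic programming over subsets finds the $s_j$ in time $2^{O(k)}$. The total time is $n^{O(1)}\Delta^{O(k)}(\log q)^{O(1)}$. ∎

The expectation in Theorem 3 equals $Z(G)/Z(G-e)$, so that theorem is the following statement.

**Corollary 7.** *Assume (1). For $e\in E$ and $r\ge1$, let $G_r$ consist of the edges within distance $r$ of $e$ in the line graph. Then*
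$$\frac{Z(G)}{Z(G-e)}=\frac{Z(G_r)}{Z(G_r-e)}\exp\bigl(O((1+\varepsilon)^{-r})\bigr).$$

*Proof.* By Theorem 6, $\log(P_G/P_{G-e})=\sum_{H\ni e}\phi_H$ is $O(g)$ on the disc $|z|\le1+\varepsilon$. Its $j$-th coefficient is therefore $O(g(1+\varepsilon)^{-j})$. The same holds for $G_r$, and the first $r$ coefficients of the two series agree. Sum the tails at $z=1$, and use $g\le\varepsilon$ and (2). ∎

## 4 Zero-freeness via a maximum principle

Put $N(H,\rho)=|F_{H,\rho}(t^H)|$. For a site $i=(v,c)$, put $\nabla_i=\sum_{e\in E(v)}\rho_{e,c}\,\partial/\partial\rho_{e,c}$.

**Definition 8.** A point $z$ with $|z|\le1+\varepsilon$ is *admissible* if, for all $H$, $\rho$, $e\in H$ and $i\in I$,
$$N(H-e,\rho)\le\exp(2+\alpha\varepsilon^2)\,N(H,\rho), \tag{A1}$$
$$|\nabla_i\log N(H,\rho)|\le\alpha\varepsilon^3. \tag{A2}$$

Since $N(\emptyset,\rho)=1$, (A1) implies $N(H,\rho)\ge\exp(-3|H|)$, so (A2) makes sense. We will show that these inequalities are strict whenever they hold. From now on, fix an admissible $z$.

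### 4.1 The barrier

Given $H$, $\rho$ and $t\in\mathbb C^I$, define
$$\theta=t-t^H,\qquad a=M^{-1}\bar\theta,\qquad w=\mathbf 1+a,$$
$$\Phi_{H,\rho}(t)=\operatorname{Re}\mathbf 1^\top\theta+\tfrac12\theta^*M^{-1}\theta+g\|\theta\|_1 .$$
Note that $\theta^*M^{-1}\theta=a^*Ma$.

An *instance* $\mathcal C=(H,\rho,S,J,b)$ consists of $(H,\rho)$ together with:

- a set $S\subseteq I$ of *pinned* sites;
- a set $J\subseteq E\setminus H$ of *marked* edges, with maximum degree $\Delta_J\le2\kappa$;
- complex numbers $b_e$ with $|b_e|\le20$, for $e\in J$.

Its polynomial and its barrier are
$$F_{\mathcal C}=\prod_{i\in S}\partial_i\prod_{e\in J}\bigl(L_e(\partial)-b_e\bigr)F_{H,\rho},\qquad W_{\mathcal C}(t)=N(H,\rho)\,3^{|S|}\,U(w)\exp\Phi_{H,\rho}(t),$$
where $U(w)=\prod_{e\in J}(p+|L_e(w)-b_e|)$.

The instances form a compact set, and $W_{\mathcal C}$ is continuous, positive and of Gaussian growth in $t$. So $|F_{\mathcal C}(t)|/W_{\mathcal C}(t)$ attains a maximum over all pairs $(\mathcal C,t)$. The ratio equals $1$ when $S=J=\emptyset$ and $t=t^H$.

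**Lemma 9 (Maximum principle).** *Every maximizer has $S=J=\emptyset$ and $t=t^H$.*

The proof ends in Section 6.2. We first record how the barrier varies. The entry bounds on $K_e$ give
$$|\log U(w+h)-\log U(w)|\lesssim\frac{\Delta_J}{pq}\bigl(\|w\|_\infty\|h\|_1+\|h\|_2^2\bigr). \tag{4}$$
Moving $t$ by $r$ moves $w$ by $M^{-1}\bar r$. Hence, by Lemma 4,
$$\log\frac{W_{\mathcal C}(t+r)}{W_{\mathcal C}(t)}\le\operatorname{Re}w^\top r+g\|r\|_1+\tfrac12r^*M^{-1}r+O\Bigl(\frac{\Delta_J}{p\varepsilon q}\Bigr)\Bigl(\|w\|_\infty\|r\|_1+\frac{\|r\|_2^2}\varepsilon\Bigr). \tag{5}$$

**Lemma 10.** *Suppose $\|w\|_\infty=O(1)$, and delete $e$ from $H$ while keeping $t$ fixed. Then $w$ changes only at the endpoints of $e$, by $O(1/(\varepsilon q))$ in each entry, and*
$$\Phi_{H-e,\rho}(t)-\Phi_{H,\rho}(t)=-2-\sum_{v\in e}\Bigl(\operatorname{Re}m(a_v)+\frac\lambda{2q}a_v^*B_ea_v\Bigr)+O(g).$$

*Proof.* Work in the block of one endpoint, and use primes for the new quantities. We have $\theta'=\theta-\mathbf 1/q$ and $M'=M+\lambda B_e/q$. So $h:=M'(a'-a)=-(\mathbf 1+\lambda B_ea)/q$ has entries $O(1/q)$, and Lemma 4 gives the first claim. Next,
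$$a'^*M'a'=a^*M'a+2\operatorname{Re}a^*h+h^*M'^{-1}h=a^*Ma-2\operatorname{Re}m(a)-\frac\lambda qa^*B_ea+O\Bigl(\frac1{\varepsilon q}\Bigr).$$
In this block the linear term of $\Phi$ changes by $-1$, and the $\ell_1$ term by at most $g$. ∎

### 4.2 Bounds at a maximizer

Fix a maximizer $(\mathcal C,t)$, with its vectors $\theta,a,w$. Put
$$\gamma=\begin{cases}g&\text{if }J=\emptyset,\\ p^3&\text{otherwise,}\end{cases}\qquad\beta=\gamma+(\varepsilon q)^{-1/2}.$$
The choice of parameters gives
$$\frac{\Delta_J+1}{p\varepsilon q}\lesssim\gamma,\qquad q^{-1/2}\le\gamma\le\beta\le2p^3 .$$

For $D\subseteq H\cup J$, let $\mathcal C-D$ be the instance with the edges of $D$ deleted. For a polynomial $X$ in variables $\xi=(\xi_i)_{i\in I}$, define
$$\langle X\rangle_D=\frac{(X(\partial)F_{\mathcal C-D})(t)}{F_{\mathcal C}(t)} .$$
We omit $D$ when it is empty, and write $\langle X\rangle_e$ when $D=\{e\}$. Any monomial containing a square has bracket zero. Set
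$$x_i=\langle\xi_i\rangle,\qquad\tilde\xi=\xi-w,\qquad\tilde L_e=L_e(\xi)-L_e(w).$$
For $e\in J$, let $\zeta_e=L_e(w)-b_e$, and let $\omega_D=\prod_{e\in D\cap J}(p+|\zeta_e|)^{-1}$.

**Lemma 11.** *We have $\|x\|_\infty\le3$, $\|w\|_\infty\le4$, $\|t\|_\infty\lesssim1$ and $\|x-w\|_\infty\lesssim\gamma$. Also $x_i=0$ for $i\in S$. If $J=\emptyset$, then*
$$\|x-w\|_\infty\le g,\qquad\operatorname{Re}\theta^\top(x-w)=g\|\theta\|_1. \tag{6}$$

*Proof.* If $i\in S$, then $x_i=0$ by multi-affinity. Otherwise, comparison with the instance in which $i$ is also pinned gives $|x_i|\le3$.

By maximality, (5) bounds $\log|F_{\mathcal C}(t+r)/F_{\mathcal C}(t)|$ from above. Letting $r\to0$ in coordinate $i$ gives
$$|x_i-w_i|\le g+O\bigl(\Delta_J/(p\varepsilon q)\bigr)\|w\|_\infty .$$
The bounds on $w$, $x-w$ and $t=t^H+M\bar a$ follow. For the identity in (6), differentiate $\log(|F_{\mathcal C}|/W_{\mathcal C})$ along $t+s\theta$, with $s$ real, at $s=0$. ∎

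In particular, $|L_e(w)|\le20$ for every edge, and $|\zeta_e|\le40$.

By Taylor's formula, the bracket extends to exponentials:
$$\langle X\exp(r^\top\tilde\xi)\rangle_D=\exp(-w^\top r)\,\frac{(X(\partial)F_{\mathcal C-D})(t+r)}{F_{\mathcal C}(t)}.$$
For vectors $r_j$ and radii $\varrho_j>0$, Cauchy's estimate reads
$$\Bigl|\Bigl\langle X\prod_jr_j^\top\tilde\xi\Bigr\rangle_D\Bigr|\le\prod_j\varrho_j^{-1}\max_{|s_j|=\varrho_j}\Bigl|\Bigl\langle X\exp\Bigl(\sum_js_jr_j^\top\tilde\xi\Bigr)\Bigr\rangle_D\Bigr|. \tag{7}$$
Call a linear form $r^\top\tilde\xi$ *spread* if $\|r\|_1\lesssim1$ and $\|r\|_\infty\lesssim1/q$. Then $\|r\|_2^2\lesssim1/q$.

Let $D\subseteq J$ and let $\mu$ be a monomial, both of arbitrary size. Then $\mu(\partial)F_{\mathcal C-D}$ is either zero or the polynomial of an instance with the same $(H,\rho)$. Maximality and (5) give
$$|\langle\mu\exp(r^\top\tilde\xi)\rangle_D|\le3^{\deg\mu}\,\omega_D\exp\bigl(O(\gamma\|r\|_1+\|r\|_2^2/\varepsilon)\bigr). \tag{8}$$

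**Lemma 12.** $\Delta_J<\kappa$.

*Proof.* Suppose $D$ is a set of $\kappa$ marked edges at a vertex $v$. For $e=uv\in D$, write
$$L_e(\xi)-b_e=\zeta_e+Y_e+X_e,\qquad Y_e=\tfrac1qw_u^\top K_e\tilde\xi_v,\qquad X_e=\tfrac1q\tilde\xi_u^\top K_e\xi_v .$$
The forms $Y_e$ are spread. In the expansion of $1=\langle\prod_{e\in D}(L_e-b_e)\rangle_D$, consider a product of $l$ factors $Y_e$ and $k$ factors $X_{e_1},\dots,X_{e_k}$, where $e_j=u_jv$. Modulo squares of variables,
$$\prod_{j=1}^kX_{e_j}=q^{-k}\sum_{\Lambda\subseteq[q],\,|\Lambda|=k}\ \mathbb E_s\Bigl[\prod_{c\in\Lambda}s_c\xi_{v,c}\prod_{j=1}^k(K_{e_j}s)^\top\tilde\xi_{u_j}\Bigr].$$
Here $s$ has independent uniform signs on $\Lambda$ and is zero elsewhere. This is Glynn's formula [Gly10]: the expectation retains exactly the bijections from $[k]$ to $\Lambda$.

We have $\|K_{e_j}s\|_1\lesssim k$ and $\|K_{e_j}s\|_2^2\lesssim k$. These vectors occupy different blocks because $G$ is simple. Let $\varrho=100/p$. Apply (7) with radius $\varrho/k$ for these $k$ forms and radius $\varrho$ for the forms $Y_e$. The total shift $r$ satisfies
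$$\|r\|_1\lesssim\varrho(k+l),\qquad\|r\|_2^2\lesssim\varrho^2(1+l^2/q)\lesssim\varrho^2 .$$
By (8), the bracket of our product has modulus at most
$$\omega_D\,\frac{3^kk^k}{k!}\,\varrho^{-k-l}\exp\bigl(O(\gamma\varrho(k+l)+\varrho^2/\varepsilon)\bigr)\le\omega_D\,(p/4)^{k+l}\exp\bigl(O(q^{3/8})\bigr).$$
Here we used $\gamma\varrho=O(p^2)$ and $1/(\varepsilon p^2)\le q^{3/8}$. Summing the expansion gives
$$1\le\exp\bigl(O(q^{3/8})\bigr)\prod_{e\in D}\frac{|\zeta_e|+p/2}{|\zeta_e|+p}\le\exp\bigl(O(q^{3/8})-\kappa p/82\bigr).$$
This is impossible, since $\kappa p\ge q^{7/16}$. ∎

There is thus room to mark further edges.

**Lemma 13.** *Let $D\subseteq H\cup J$ have bounded size, let $T\subseteq D\cap H$, and let $\mu$ be a monomial of bounded degree. Then, with constants depending only on these bounds,*
$$\Bigl|\Bigl\langle\mu\prod_{e\in T}\tilde L_e\cdot\exp(r^\top\tilde\xi)\Bigr\rangle_D\Bigr|\lesssim\omega_D\,p^{|T|}\exp\bigl(O(\gamma\|r\|_1+\|r\|_2^2/\varepsilon)\bigr).$$

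*Proof.* We may assume $\mu$ is squarefree and avoids $S$. Obtain $\mathcal C'$ from $\mathcal C-D$ by pinning the sites of $\mu$ and marking each $e\in T$ with $b_e=L_e(w)$. By Lemmas 11 and 12, this is an instance.

By Lemma 10, its vector $w'$ at $t$ satisfies $\|w'-w\|_\infty\lesssim1/(\varepsilon q)$ and $\|w'-w\|_1\lesssim1/\varepsilon$, and $\Phi$ changes by $O(1)$. By (A1), $N$ grows by at most a constant factor. By (4), so does the weight of the remaining old marks. Each new mark has weight at most $2p$. Hence $W_{\mathcal C'}(t)\lesssim\omega_Dp^{|T|}W_{\mathcal C}(t)$. Now apply maximality at $(\mathcal C',t+r)$, and (5) for $\mathcal C'$. ∎

For $e\in H\setminus D$, we have the identity
$$\langle X\rangle_D=L_e(w)\langle X\rangle_{D+e}+\langle X\tilde L_e\rangle_{D+e}. \tag{9}$$
Taking $X=1$ and $D=\emptyset$ gives $L_e(w)\langle1\rangle_e=1+O(p)$. Both factors are $O(1)$, so
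$$|L_e(w)|=\Theta(1),\qquad|\langle1\rangle_e|=\Theta(1)\qquad(e\in H). \tag{10}$$

## 5 Recursion and marginals at a maximizer

### 5.1 The recursion

For every polynomial $Q$, the polynomials $Q$ and $t_i\xi_iQ+\xi_i\,\partial Q/\partial\xi_i$, acting as differential operators on $\prod_jt_j$, give the same value at $t$. To see this, check the powers $\xi_i^k$ for $k=0$, $k=1$ and $k\ge2$. By the product rule, for $i=(v,c)\notin S$,
$$\langle X\rangle_D=t_i\langle\xi_iX\rangle_D+\Bigl\langle\xi_i\frac{\partial X}{\partial\xi_i}\Bigr\rangle_D+\frac1q\sum_{e=uv\in(H\cup J)(v)\setminus D}\langle\xi_i(K_e\xi_u)_cX\rangle_{D+e}. \tag{11}$$
Define
$$\tau_i(y)=t_i+\frac1q\sum_{e=uv\in H(v)}\frac{(K_ey_u)_c}{L_e(y)} .$$
We use the recursion to improve Lemma 13.

**Lemma 14.** *Let $e\in H\cup J$, and let $i,j,k$ be distinct sites at the endpoints of $e$. Then*
$$|\langle\tilde\xi_i\rangle_e|+|\langle\tilde L_e\rangle_e|\lesssim\beta\,\omega_{\{e\}},\qquad|\langle\tilde\xi_i\tilde\xi_j\rangle_e|+|\langle\tilde\xi_i\tilde\xi_j\tilde\xi_k\rangle_e|\lesssim\beta^2\omega_{\{e\}} .$$

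*Proof.* A *term* is a bracket $\langle\mu Q\rangle_D$, where $\mu$ is a monomial and $Q$ is a product of spread forms and of factors $\tilde L_f$ for distinct $f\in D\cap H$. We require $|D|$, $\deg\mu$, the number of factors and the constants in "spread" to be bounded. Each step below enlarges these bounds by a bounded amount. Only boundedly many steps are used, so the final constants are absolute.

Give each spread form the *price* $\beta$, and each $\tilde L_f$ some price in $[\beta,1]$. The price of a term is $\omega_D$ times the product of the prices of its factors. The price of a linear combination of terms is the sum of their prices, weighted by the moduli of the coefficients.

For $\pi\in[\beta,1]$, let $\mathsf P(\pi)$ be the assertion that every term is $O(\text{its price})$ when all $\tilde L_f$ have price $\pi$. Lemma 13 and (7), with radii $1/\beta$, give $\mathsf P(p)$.

*Step 1: removing one centered variable.* Assume $\mathsf P(\pi)$. Let $\langle X\rangle_D$ be a term with $X=\mu Q$ and arbitrary prices. Suppose $i=(v,c)$ does not occur in $\mu$. We express $\langle\tilde\xi_iX\rangle_D$ as a combination of terms whose price is $O(\pi)$ times that of $\langle X\rangle_D$. Every newly created $\tilde L_f$ gets price $\pi$.

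If $i\in S$, the bracket is $-w_i\langle X\rangle_D$, and $|w_i|\lesssim\gamma$. Otherwise, (9) and (11) give
$$\langle X\rangle_D=\tau\langle\xi_iX\rangle_D+\mathcal R .$$
Here $\tau=\tau_i(w)+O(1/q)$ is $\tau_i(w)$ with the edges of $D$ omitted, and
$$\begin{aligned}\mathcal R={}&\langle\xi_iYX\rangle_D-\frac1q\sum_{f=uv\in H(v)\setminus D}\frac{\langle\xi_i(K_f\xi_u)_c\tilde L_fX\rangle_{D+f}}{L_f(w)}\\&+\frac1q\sum_{f=uv\in J(v)\setminus D}\langle\xi_i(K_f\xi_u)_cX\rangle_{D+f}+\Bigl\langle\xi_i\mu\frac{\partial Q}{\partial\xi_i}\Bigr\rangle_D,\\ Y={}&\frac1q\sum_{f=uv\in H(v)\setminus D}\frac{(K_f\tilde\xi_u)_c}{L_f(w)} .\end{aligned}$$
The form $Y$ is spread, by (10) and because $G$ is simple. Relative to $\langle X\rangle_D$, the four parts of $\mathcal R$ have prices
$$O(\beta),\qquad O(\pi),\qquad O\bigl(\Delta_J/(pq)\bigr),\qquad O\bigl(1/(q\beta)\bigr).$$
For the last part, differentiation replaces a factor of price at least $\beta$ by a polynomial whose coefficients have total modulus $O(1/q)$. All four relative prices are $O(\pi)$.

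The case $X=1$, $D=\emptyset$ and $\mathsf P(\pi)$ give $\tau_i(w)x_i=1+O(\pi)$. Since $\tau_i(w)=O(1)$ and $|x_i-w_i|\lesssim\gamma$, we get $1-w_i\tau=O(\pi)$. The required expression is
$$\langle\tilde\xi_iX\rangle_D=(1-w_i\tau)\langle\xi_iX\rangle_D-w_i\mathcal R .$$

*Step 2: removing two centered variables.* Suppose also that $e\in D$, that $\tilde L_e$ is not a factor of $Q$, and that $i\ne j$ are sites at the endpoints of $e$ not occurring in $\mu$. The identities of Step 1 remain true with $\tilde\xi_j$ inserted in every bracket.

Apart from $\xi_i$, each variable that they add to $\mu$ lies at the far end of an edge $f\ne e$ at $v$. Since $G$ is simple, this variable is not $\xi_j$. We may therefore apply Step 1 again at $j$. Thus $\langle\tilde\xi_i\tilde\xi_jX\rangle_D$ is a combination of terms of relative price $O(\pi^2)$.

*Step 3: $\mathsf P(\pi)$ implies $\mathsf P(\pi')$ for $\pi'=\beta+\pi^2$ and $\pi\le p$.* Allow each $\tilde L_f$ to have price $\pi$ or $\pi'$. We show that every term is $O(\text{its price})$, by induction on the number of factors priced $\pi'$. The base case is $\mathsf P(\pi)$. Otherwise expand one such factor, with $e=uv$, as
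$$\tilde L_e=Y'+\frac1q\sum_{c,c'}K_e(c,c')\,\tilde\xi_{u,c}\tilde\xi_{v,c'}, \tag{12}$$
where $Y'$ is spread.

The pairs of sites that meet $\mu$ have coefficients of total modulus $O(1/q)$, and we expand them into monomials. The other pairs have coefficients of total modulus $O(1)$, and Step 2 applies to them. So $\tilde L_e$ is replaced at price $O(\beta+1/q+\pi^2)=O(\pi')$. All resulting terms have fewer factors priced $\pi'$, which completes the induction.

Starting from $\mathsf P(p)$, three applications of Step 3 give $\mathsf P(\beta)$, because $p^8\le\beta$. The lemma now follows from Steps 1 and 2 with $\pi=\beta$, $D=\{e\}$ and $X\in\{1,\xi_k\}$, together with (12). ∎

### 5.2 Mean-field equations

**Lemma 15.** $J=\emptyset$.

*Proof.* Suppose $e\in J$. By (8), $|\langle1\rangle_e|\le\omega_{\{e\}}$. Lemma 14 then gives the contradiction
$$1=|\zeta_e\langle1\rangle_e+\langle\tilde L_e\rangle_e|\le\frac{|\zeta_e|+O(\beta)}{|\zeta_e|+p}<1 .\qquad∎$$

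From now on $\gamma=g$, the relations (6) hold, and $\beta^2\lesssim\alpha^4\varepsilon^3=\alpha^2\varepsilon g$.

**Lemma 16.** *Let $e\in H$, and let $\mu$ be a squarefree monomial of degree at most two in the sites at the endpoints of $e$. Then*
$$\langle\mu\rangle_e=\frac{\mu(x)}{L_e(x)}+O(\beta^2). \tag{13}$$
*Moreover, for every site $i\notin S$,*
$$x_i\,\tau_i(x)=1+O(\beta^2). \tag{14}$$

*Proof.* For sites at the endpoints of $e$, put $x_i'=\langle\xi_i\rangle_e/\langle1\rangle_e$. By (10) and Lemma 14, $x_i'=w_i+O(\beta)$. For a squarefree monomial $\mu$ of degree at most three in these sites,
$$\langle\mu\rangle_e=\langle1\rangle_e\,\mu(x')+O(\beta^2).$$
Indeed, when both sides are expanded about $w$, the constant and linear parts agree, and the rest is $O(\beta^2)$ by Lemma 14.

The coefficients of $L_e$ have total modulus $O(1)$. Those involving a given site have total modulus $O(1/q)=O(\beta^2)$. Therefore
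$$1=\langle L_e\rangle_e=\langle1\rangle_eL_e(x')+O(\beta^2),\qquad x_i=\langle\xi_iL_e\rangle_e=x_i'\langle1\rangle_eL_e(x')+O(\beta^2).$$
Hence $x_i'=x_i+O(\beta^2)$, and (13) follows. Substituting (13) into (11), with $X=1$ and $D=\emptyset$, gives (14). ∎

## 6 Locating the maximizer

### 6.1 Marginal bounds

We compare the maximizer with instances in which an edge is deleted, or the weights of one color are reduced.

**Lemma 17.** *For $e\in H$ and $v\in e$, we have $m(a_v)=O(\sqrt\alpha\,\varepsilon)$ and $L_e(x)=1+O(\sqrt\alpha\,\varepsilon)$.*

*Proof.* Let $e=uv$. At each endpoint, put
$$r_v=\tfrac1qa_v^*R_ea_v,\qquad s_v=\tfrac1qa_v^*B_ea_v=|m(a_v)|^2+r_v,\qquad n_v=\sqrt{|m(w_v)|^2+(1+\varepsilon)r_v}.$$
We have
$$L_e(w)=m(w_u)m(w_v)+\tfrac zq\,a_u^\top R_ea_v, \tag{15}$$
so $|L_e(w)|\le n_un_v$ by Cauchy–Schwarz. Also
$$\operatorname{Re}m(a_v)+\tfrac\lambda2s_v\ge\tfrac12(n_v^2-1)+\varepsilon s_v .$$

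By (6) and (13), $|\langle1\rangle_e|\ge(1-O(g))/(n_un_v)$. By maximality, $|\langle1\rangle_e|\le W_{\mathcal C-e}(t)/W_{\mathcal C}(t)$. Bounding this ratio with (A1) and Lemma 10, we obtain
$$\sum_{v\in e}\Bigl(\frac{n_v^2-1}2-\log n_v+\varepsilon s_v\Bigr)\lesssim\alpha\varepsilon^2 .$$
Since $(y^2-1)/2-\log y\ge(y-1)^2/2$, this gives $n_v=1+O(\sqrt\alpha\,\varepsilon)$ and $s_v\lesssim\alpha\varepsilon$. Consequently
$$2\operatorname{Re}m(a_v)=n_v^2-1-O(s_v)=O(\sqrt\alpha\,\varepsilon).$$

As $J=\emptyset$, the polynomial $F_{\mathcal C}$ is homogeneous in $t_v$. Euler's identity shows that $t_v^\top x_v$ is real. On the other hand, $t=t^H+M\bar a$ gives
$$\operatorname{Im}\tfrac1qt_v^\top w_v=\bigl(\varepsilon+3\varepsilon d_H(v)/q\bigr)\operatorname{Im}m(a_v).$$
By (6), $|\operatorname{Im}m(a_v)|\lesssim g/\varepsilon=\alpha^2\varepsilon$. This proves the first claim. The second follows from (6), (15) and $r_u,r_v\lesssim\alpha\varepsilon$. ∎

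**Lemma 18.** *Let $\eta_v=\Pi^\perp a_v$. For every site $(v,c)$,*
$$\frac1q\sum_{e=uv\in H(v)}\rho_{e,c}\bigl(|\eta_{u,c}|^2+|\eta_{v,c}|^2\bigr)\lesssim\alpha\varepsilon^2, \tag{16}$$
$$\frac1q\sum_{e=uv\in H(v)}\bigl(|(R_ea_u)_c|+|(R_ea_v)_c|\bigr)\lesssim\sqrt\alpha\,\varepsilon. \tag{17}$$

*Proof.* Let $i=(v,c)$, and let $\Sigma$ be the left side of (16). Scaling down the weights $\rho_{e,c}$, $e\in E(v)$, cannot increase $|F_{\mathcal C}|/W_{\mathcal C}$. Hence
$$\nabla_i\log|F_{\mathcal C}(t)|\ge\nabla_i\log N+\nabla_i\Phi .$$
Differentiating $M^{-1}$ gives $\nabla_i\Phi=\lambda\Sigma/2$. By (13),
$$\frac{\nabla_iF_{\mathcal C}(t)}{F_{\mathcal C}(t)}=\frac zq\sum_{e=uv\in H(v)}\rho_{e,c}\frac{(\Pi^\perp x_u)_c(\Pi^\perp x_v)_c}{L_e(x)}+O(\beta^2). \tag{18}$$
Lemma 17 gives $|z/L_e(x)|\le1+2\varepsilon$. By (6), for every vertex $u$,
$$|(\Pi^\perp x_u)_c|^2\le(1+\varepsilon/2)|\eta_{u,c}|^2+O(g^2/\varepsilon).$$
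Together with (A2), these bounds imply
$$\lambda\Sigma\le(1+2\varepsilon)(1+\varepsilon/2)\Sigma+O(\alpha\varepsilon^3)\le(1+2.6\varepsilon)\Sigma+O(\alpha\varepsilon^3).$$
This proves (16). For (17), write $(R_ea_u)_c=\rho_{e,c}\eta_{u,c}-m(\rho_e\eta_u)$, and likewise for $a_v$. Then apply Cauchy–Schwarz with (16), both for the color $c$ and averaged over all colors. ∎

**Lemma 19.** *We have $S=\emptyset$, and $|x_i|^2\le1+1.4\varepsilon$ for every site $i$.*

*Proof.* Let $i=(v,c)$ and $\ell=\frac1q\sum_{e\in H(v)}\rho_{e,c}$. Recall that $i\in S$ would imply $|w_i|\le g$.

*Case $\ell>\varepsilon/10$.* Lemma 17 and (16) give $|a_i|\lesssim\sqrt\alpha$, so $i\notin S$. Lemma 17 and (17) give
$$(Ma)_i=(1-\varepsilon)a_i+O(\sqrt\alpha\,\varepsilon),\qquad\frac1q\sum_{e=uv\in H(v)}\frac{(K_ex_u)_c}{L_e(x)}=\frac{d_H(v)}q+O(\sqrt\alpha\,\varepsilon).$$
Thus $\tau_i(x)=1+(1-\varepsilon)\bar a_i+O(\sqrt\alpha\,\varepsilon)=\bar x_i+O(\sqrt\alpha\,\varepsilon)$. By (14), $|x_i|^2=1+O(\sqrt\alpha\,\varepsilon)$.

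*Case $\ell\le\varepsilon/10$.* Let $\mathbf e_i$ be the coordinate vector. The entries of $M\mathbf e_i-(1-\varepsilon-\lambda\ell)\mathbf e_i$ are $O(1/q)$. By Lemma 4,
$$(M^{-1})_{ii}=\frac1{1-\varepsilon-\lambda\ell}+O\Bigl(\frac1{\varepsilon q}\Bigr)\le1+1.3\varepsilon .$$
Suppose $i\in S$, and let $\mathcal C'$ be $\mathcal C$ with $i$ unpinned. Then $F_{\mathcal C}=\partial_iF_{\mathcal C'}$ and $W_{\mathcal C'}=W_{\mathcal C}/3$. Cauchy's estimate with radius $1$, maximality and (5) give
$$1\le\tfrac13\exp\bigl(2g+(1+1.3\varepsilon)/2\bigr)<1 .$$
So $i\notin S$.

Since $F_{\mathcal C}$ is affine in $t_i$, maximality, (5) and (6) give, for all $r\in\mathbb C$,
$$\log|1+x_ir|\le\operatorname{Re}(x_ir)+2g|r|+\tfrac12(1+1.3\varepsilon)|r|^2 .$$
Choose $|r|=\alpha\varepsilon$ with $x_ir$ purely imaginary. This gives $|x_i|^2\le1+1.3\varepsilon+O(\alpha\varepsilon)$. ∎

### 6.2 Proof of zero-freeness

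*Proof of Lemma 9.* By Lemmas 15 and 19, it remains to show that $\theta=0$. Put $y=x-\mathbf 1$. For $e=uv\in H$,
$$K_ex_u-L_e(x)\mathbf 1=zR_ey_u-m(x_u)\Pi y_v-\tfrac zq\,\mathbf 1\,(R_ey_u)^\top y_v .$$
Hence $\tau(x)-\mathbf 1=\theta+(A+\mathcal E)y$, where $\mathcal E$ is the linear map
$$(\mathcal Ef)_v=\frac1q\sum_{e=uv\in H(v)}\Bigl[\Bigl(\frac1{L_e(x)}-1\Bigr)zR_ef_u-\Bigl(\frac{m(x_u)}{L_e(x)}-1\Bigr)\Pi f_v-\frac{z\,\mathbf 1\,(R_ey_u)^\top f_v}{qL_e(x)}\Bigr].$$
By Lemma 17, (17) and (6), the absolute row and column sums of $\mathcal E$ are $O(\sqrt\alpha\,\varepsilon)$. So $\|\mathcal E\|_\infty$ and $\|\mathcal E\|_2$ are $O(\sqrt\alpha\,\varepsilon)$.

Since $\tau_i(x)=O(1)$, equation (14) shows that $|x_i|=\Theta(1)$ and $\tau_i(x)=1/x_i+O(\beta^2)$. Therefore
$$y/x+(A+\mathcal E)y=-\theta+f,\qquad\|f\|_\infty\lesssim\beta^2 .$$

We first absorb the error $f$. The matrix $\operatorname{diag}(w/x)+A+\mathcal E$ is within $O(\sqrt\alpha\,\varepsilon)$ of $\mathrm{Id}+A$ in the norm $\|\cdot\|_\infty$. By Lemma 4, there is a vector $h$ with
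$$(w/x)h+(A+\mathcal E)h=f,\qquad\|h\|_\infty\lesssim\beta^2/\varepsilon\lesssim\alpha^2g .$$
In particular, $\|h\|_\infty\le g/2$. Put $\varphi=y-h$ and $\psi=\varphi/x$. Then
$$\psi=-\theta-(A+\mathcal E)\varphi+ah/x. \tag{19}$$

By (6) and $\theta=M\bar a$, we have
$$\operatorname{Re}a^*M\varphi=\operatorname{Re}\theta^\top\varphi\ge a^*Ma+\tfrac g2\|\theta\|_1 .$$
Since $2\operatorname{Re}a^*M\varphi\le a^*Ma+\varphi^*M\varphi$, it follows that
$$\varphi^*M\varphi\ge a^*Ma+g\|\theta\|_1. \tag{20}$$
Lemma 19 gives $\|\varphi\|_2^2\le(1+1.4\varepsilon)\|\psi\|_2^2$. Together with (20) and Lemma 4, this gives $\|a\|_2\lesssim\|\psi\|_2/\sqrt\varepsilon$.

Now multiply (19) by $\psi^*$. Cauchy–Schwarz for the positive semidefinite matrices $M$, $R_e$ and $\Pi$ gives
$$\begin{aligned}|\psi^*\theta|&\le\tfrac12(\psi^*M\psi+a^*Ma),\\ |\psi^*A\varphi|&\le\tfrac\lambda2(\psi^*B\psi+\varphi^*B\varphi)=\tfrac{1-\varepsilon}2\bigl(\|\psi\|_2^2+\|\varphi\|_2^2\bigr)-\tfrac12(\psi^*M\psi+\varphi^*M\varphi).\end{aligned}$$
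The other two contributions are $O(\sqrt\alpha\,\varepsilon+g/\sqrt\varepsilon)\|\psi\|_2^2=O(\sqrt\alpha\,\varepsilon)\|\psi\|_2^2$. Using (20), we conclude that
$$\|\psi\|_2^2\le\bigl((1-\varepsilon)(1+0.7\varepsilon)+O(\sqrt\alpha\,\varepsilon)\bigr)\|\psi\|_2^2-\tfrac g2\|\theta\|_1 .$$
The coefficient on the right is less than $1$. Hence $\theta=0$. ∎

*Proof of Theorem 6.* Let $z$ be admissible. By Lemma 9, the maximum of $|F_{\mathcal C}|/W_{\mathcal C}$ is $1$. So for *every* $(H,\rho)$, the choice $S=J=\emptyset$, $t=t^H$ is a maximizer, and all the preceding estimates apply to it. At this point $w=\mathbf 1$ and $\|x-\mathbf 1\|_\infty\le g$.

By (18), $|\nabla_i\log N(H,\rho)|\lesssim g^2+\beta^2\lesssim\alpha^4\varepsilon^3$. Thus (A2) is strict.

For $e\in H$, put $r=t^{H-e}-t^H$ and $\chi(s)=\langle\exp(s\,r^\top\tilde\xi)\rangle_e$. The form $r^\top\tilde\xi$ is spread, and $w^\top r=2$. Lemma 13 gives $\chi(s)=O(1)$ for $|s|\le1/\beta$, so $\chi(1)=\chi(0)+\chi'(0)+O(\beta^2)$. By (13), $\chi(0)=1+O(g)$ and $\chi'(0)=O(g)$. Therefore
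$$\frac{F_{H-e,\rho}(t^{H-e})}{F_{H,\rho}(t^H)}=\exp(2)\,\chi(1)=\exp(2)\,(1+O(g)). \tag{21}$$
Since $g=\alpha^2\varepsilon^2$, (A1) is strict as well.

There are finitely many sets $H$, and $\rho$ ranges over a compact set. Strictness therefore shows that the admissible set is open in the disc $|z|\le1+\varepsilon$. It is also closed, because (A1) keeps every $N(H,\rho)$ bounded away from zero.

The point $z=0$ is admissible. There $N$ does not depend on $\rho$, and (A1) follows from (3) and
$$\frac{\nu(d-1)}{\nu(d)}=\Bigl(1+\frac1{q-d}\Bigr)^{q-d}\le\exp(1).$$
Since the disc is connected, all its points are admissible. By (3), $P_H(z)\ne0$ throughout the disc. Finally, dividing (21) for $\rho\equiv1$ by its value at $z=0$ gives $P_{H-e}(z)/P_H(z)=1+O(g)$. ∎

### 6.3 Limit of the approach

The exponent $3/4$ comes from two demands on the coefficient $g$ of the $\ell_1$ term. It must exceed the propagated error $\beta^2/\varepsilon\approx1/(\varepsilon^2q)$ in Section 6.2. It must also be small compared with $\varepsilon^2$ in Section 6.1. Together these require $\varepsilon\gg q^{-1/4}$.

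Simplicity of $G$ cannot be dropped from Theorem 6. A triangle in which every edge has multiplicity $\Delta/2$ has $P_G(1)=0$ whenever $\Delta\le q<3\Delta/2$. For simple graphs, we leave open whether an **FPTAS** exists for all $q\ge\Delta+1$.
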